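\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\I}[1]{\mathbf{1}_{#1}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\conn}[1]{\xleftrightarrow{\,#1\,}}
\newcommand{\nconn}[1]{\overset{#1}{\nleftrightarrow}}
\renewcommand{\phi}{\varphi}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rmk}[theo]{Remark}

\title{On two-arm inequalities and finite clusters of the
Gaussian free field at the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}

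\begin{document}
\maketitle

\begin{abstract}
We prove polynomial two-arm inequalities, uniform in the level, for the
excursion sets of the Gaussian free field on $\Z^d$, $d\geq3$. We deduce
that at the critical level the radius of finite clusters has at least a
power-law tail, whether or not an infinite cluster exists there. The
existence of such an infinite cluster is not decided.
\\[.2cm]\textbf{Keywords:} percolation, Gaussian free field, two-arm event,
finite-size criterion
\\[.2cm]\textbf{AMS subject classifications:} Primary 60K35, 82B43.
\end{abstract}

\section{Two-arm inequalities}
\label{s_twoarm}

We write $|x|$ for the $\ell^\infty$-norm of $x\in\Z^d$. For real $r\geq1$,
put $\Lambda_r(x)=\{y:|y-x|\leq r\}$ and
$\partial\Lambda_r(x)=\{y:|y-x|=\lfloor r\rfloor\}$, omitting $x$ when $x=0$.
Let $\phi$ be the Gaussian free field (GFF) on $\Z^d$, $d\geq 3$. This is the
centered Gaussian field whose covariance is the Green function $g$ of simple
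random walk, and $g(x,y)\leq C|x-y|^{2-d}$ for $x\neq y$, see
\cite[Theorem 1.5.4]{Lawler}. The positive constants $c,C$ depend only on $d$
and may change from one occurrence to the next. ``Large'' means larger than
such a constant.

A vertex $x$ is \emph{$h$-open} if $\phi_x\geq h$. The \emph{$h$-clusters} of
$V\subseteq\Z^d$ are the nearest-neighbor components of the set of $h$-open
vertices of $V$. We write $K\conn{h}K'$ if an $h$-open path joins $K$ to $K'$.
This section concerns the \emph{two-arm event}
\[
 \cA_h(m,n)=\big\{\text{two distinct $h$-clusters of $\Lambda_n$ meet both
 $\Lambda_m$ and $\partial\Lambda_n$}\big\}.
\]
For Bernoulli percolation, a polynomial bound on its probability goes back to
the uniqueness argument of \cite{AKN,GGR} when $m$ is fixed. It is due to
Cerf~\cite{Cerf} when $m$ is a small power of $n$; see also
\cite[Proposition 1]{DKT}. For the GFF, local uniqueness at each fixed
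supercritical level was established in~\cite{DGRS}, with constants that are not
controlled near the critical level. Our aim is to obtain bounds that do not
depend on the level.

We begin with an inequality that reduces the problem to the volumes of clusters.
Call an $h$-cluster of $\Lambda_n$ a \emph{boundary cluster} if it meets
$\partial\Lambda_n$, and let
\[
 S_h(n)=\sum_{\cC}|\cC\cap\Lambda_{3n/4}|^{1/2},
\]
where the sum runs over the boundary clusters.

\begin{prop}
\label{p_count}
Let $m$ be a large integer and $m^3\leq n\leq e^{\sqrt m}$. If $h\in\R$ satisfies
$\IP[0\conn{h}\partial\Lambda_m]\geq m^{-2d}$, then
\begin{equation}
\label{e_count}
 \IP[\cA_h(m,2n)]\leq m^{23d^2}n^{-d}\big(1+\IE S_h(n)\big).
\end{equation}
\end{prop}

A crude bound on $S_h(n)$ already gives the analogue of Cerf's theorem.

\begin{theo}
\label{t_uniform}
Let $\alpha=1/(50d^2)$. For all $h\in\R$ and $n\geq1$,
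\[
 \IP[\cA_h(n^\alpha,n)]\leq Cn^{-\alpha}.
\]
\end{theo}

To glue clusters along a segment of length $n$ one needs an exponent larger
than~$1$, which Theorem~\ref{t_uniform} does not provide. The main result of this
section is that such an exponent holds as soon as small boxes are very likely to
have \emph{one} arm. From now on, $\beta=1/(400d^2)$.

\begin{theo}
\label{t_boost}
Let $n$ be large, $m=\lfloor n^\beta\rfloor$ and $h\in\R$. Then
\[
 \IP[\Lambda_m\nconn{h}\partial\Lambda_n]\leq n^{-d-2}
 \quad\Longrightarrow\quad
 \IP[\cA_h(m+1,n)]\leq n^{-4/3}.
\]
\end{theo}

The long-range correlations of $\phi$ are handled by the next lemma. For an event
$A\subseteq\R^{\Z^d}$, let $A^\delta$ be the set of configurations within uniform
distance $\delta$ of some element of~$A$. We say that $A$ is \emph{supported} on $K$
if it depends only on the coordinates in~$K$. (The events we use are finite unions of
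products of intervals, so $A^\delta$ is measurable.)

\begin{lem}
\label{l_tools}
\emph{(i)} Let $K_1,K_2$ be finite sets at distance at least $s\geq1$, let $\delta>0$,
and put $\varepsilon=2|K_2|\exp(-c\delta^2s^{d-2})$. There is a
$\sigma(\phi_{K_1})$-measurable event $G$ with $\IP[G^c]\leq\varepsilon$ such that, for
every $A$ supported on $K_2$,
\[
 \IP[A\mid\phi_{K_1}]\leq\IP[A^\delta]+\varepsilon\qquad\text{a.s.\ on }G.
\]
Hence $\IP[A'\cap A]\leq\IP[A']\,\IP[A^\delta]+2\varepsilon$ if $A'$ is supported on $K_1$.

\emph{(ii)} If $A$ is supported on $\Lambda_{2n}$ and $|t|\leq4n^{-(d-2)/2}$, then
\[
 \IP[\phi+t\in A]\leq C\,\IP[A]^{1/2}.
\]

\emph{(iii)} If $m$ is a large integer and $F$ is increasing and supported on
$\Lambda_{2m}$, then with probability at least $1-e^{-cm}$,
\[
 \IP\big[F\mid \phi_x,\,x\notin\Lambda_{m^2}\big]\geq c\,\IP[F]^2-e^{-cm}.
\]
\end{lem}

Part (i) is the conditional decoupling inequality of Popov and R\'ath
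\cite[Theorem 1.2 and Proposition 1.4]{PR}, restated for events that need not be
monotone; the proof is theirs. Part (ii) is a standard consequence of the
Cameron--Martin formula.

We apply (iii) in many boxes at once. For an integer $m\geq2$ and
$z\in(2m^2+3)\Z^d$, we call $B_z=\Lambda_{m^2}(z)$ an \emph{$m$-tile} and
$\overline B_z=\Lambda_{m^2+1}(z)$ its \emph{closure}. The closures are disjoint. By the
Markov property (see \cite[Lemma 1.2]{RS}), given the field outside finitely many tiles,
the fields inside these tiles are independent. The field inside $B_z$ is then Gaussian,
its mean is determined by the values on $\overline B_z\setminus B_z$, and its covariance
is the killed Green function. Gaussian vectors with nonnegative covariances satisfy the
FKG inequality~\cite{Pitt}. This applies both to these conditional laws and to $\IP$.

\begin{rmk}
\label{r_credit}
The exploration martingale in the proof of Proposition~\ref{p_count} comes from
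\cite{AKN,GGR}, and the two-point bound \eqref{e_twopoint} is obtained as in~\cite{Cerf}.
Step \eqref{e_FKG}, which avoids any finite-energy modification, is taken from Wu and Yang
\cite[Lemma 3.1]{WY2}, who use it for the random-cluster model. Improving a two-arm bound by
counting clusters and iterating is an idea of~\cite{Cerf}. The comparison of a
surface-order number of contacts with the square root of a volume, on which
Theorem~\ref{t_boost} rests, also underlies~\cite{WY1}.
\end{rmk}

Section~\ref{s_critical} applies these results at the critical level. Their proofs are in
Section~\ref{s_proofs}.

\section{Finite clusters at the critical level}
\label{s_critical}

Let $\cC_h$ be the $h$-cluster of $\Z^d$ containing the origin, and let
$\rad(\cC_h)=\sup\{|x|:x\in\cC_h\}$, with $\rad(\emptyset)=0$. Define
\[
 \theta(h)=\IP[\rad(\cC_h)=\infty],\qquad h_*=\inf\{h\in\R:\theta(h)=0\}.
\]
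It is shown in \cite{BLM,RS} that $0\leq h_*<\infty$. For every $h\neq h_*$, the radius of a
finite cluster has a stretched exponential tail~\cite{DGRS}. The tail is in fact exponential
for $d\geq4$, and exponential up to a logarithmic correction for $d=3$~\cite{GRS}.

These results do not describe what happens at $h_*$. In particular, they leave room for a
transition of first order, with an infinite cluster at $h_*$ and a correlation length that
stays bounded as $h\uparrow h_*$. Lower bounds on critical crossing probabilities do not
exclude this, since the crossings might belong to the infinite cluster. The following theorem
excludes it in every dimension.

\begin{theo}
\label{t_main}
Let $d\geq3$ and $\kappa=1200d^2(2d+6)$. For every large integer $R$ and every $h$ with
$|h-h_*|\leq R^{-\kappa}$,
\begin{align}
\label{e_block}
 \IP[\Lambda_R\nconn{h}\partial\Lambda_{R^\kappa}]&\geq R^{-\kappa},\\
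\label{e_tail}
 \IP[R\leq\rad(\cC_h)\leq R^\kappa]&\geq R^{-\kappa}.
\end{align}
\end{theo}

We have not tried to optimize $\kappa$. Letting $R\to\infty$ at $h=h_*$, and taking
$R=\lfloor|h-h_*|^{-1/\kappa}\rfloor$ otherwise, we obtain:

\begin{cor}
\label{c_moments}
For $p>\kappa$, the moment $\IE[\rad(\cC_h)^p;\,\rad(\cC_h)<\infty]$ is infinite at $h=h_*$.
It is at least a constant times $|h-h_*|^{1-p/\kappa}$ as $h\to h_*$ from either side.
Moreover, if there is an infinite $h_*$-cluster, then its distance from the origin has an
infinite moment of order $\kappa$.
\end{cor}

Theorem~\ref{t_main} is deduced from a finite-size criterion for the supercritical phase. The
criterion involves a single monotone event at a single scale, and assumes nothing about
uniqueness.

\begin{theo}
\label{t_criterion}
If $n$ is a large integer, $h\in\R$ and
\begin{equation}
\label{e_criterion}
 \IP[\Lambda_{n^\beta}\nconn{h}\partial\Lambda_{2n}]\leq n^{-2d-5},
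\end{equation}
then $h_*\geq h+n^{-(d-2)/2}$.
\end{theo}

We need a renormalization lemma of a familiar kind (compare \cite[Section 2]{RS}). Let $\GG$ be
either $\Z^d$ with nearest-neighbor paths, or the plane $\Z^2\times\{0\}^{d-2}$ with $*$-paths,
that is, paths whose steps have $\ell^\infty$-length one. Given an event $B$, call $y\in\GG$
\emph{$B$-bad} if $(\phi_{y+x})_{x\in\Z^d}\in B$. Let $\Cr(B,r)$ be the event that a path of
$B$-bad vertices in $\GG\cap\Lambda_{2r}$ joins $\Lambda_r$ to $\partial\Lambda_{2r}$.

\begin{lem}
\label{l_renorm}
Let $L$ be a large integer, let $B$ be supported on $\Lambda_L$, and let
$\eta\geq L^{-(d-2)/2}$. Put $\ell=\lfloor L^{1/(24d)}\rfloor$ and $L_k=\ell^kL$. If
$\IP[\Cr(B^\eta,L)]\leq L^{-1/4}$, then
\[
 \IP[\Cr(B,L_k)]\leq\ell^{-3d(k+2)}\qquad\text{for all }k\geq0.
\]
\end{lem}

\begin{proof}
Let $\eta_k=2^{-k}\eta$ and $p_k=\IP[\Cr(B^{\eta_k},L_k)]$. It suffices to prove that
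$p_k\leq\ell^{-3d(k+2)}$. For $k=0$ this is the assumption.

A path realizing $\Cr(B^{\eta_{k+1}},L_{k+1})$ visits both $\partial\Lambda_{L_{k+1}}$ and
$\partial\Lambda_{2L_{k+1}}$. Choose $x_1,x_2\in L_k\GG$ within distance $L_k$ of a vertex of the
path on the first and on the second sphere, respectively. There are at most $C\ell^{2d}$ possible
pairs, and the translates of $\Cr(B^{\eta_{k+1}},L_k)$ by $x_1$ and by $x_2$ both occur. These two
events are supported on the boxes $\Lambda_{3L_k}(x_i)$, which are at distance at least
$L_{k+1}/2$.

Apply Lemma~\ref{l_tools}(i) with $\delta=\eta_{k+1}$. Since
$\Cr(B^{\eta_{k+1}},L_k)^{\delta}\subseteq\Cr(B^{\eta_k},L_k)$, we get
\[
 p_{k+1}\leq C\ell^{2d}\Big(p_k^2+CL_k^d\exp\big(-c\,4^{-k}\ell^{k+1}\big)\Big).
\]
For large $L$, the second term in the parentheses is at most $\ell^{-6d(k+2)}$ for every $k$. The
induction hypothesis then gives
$p_{k+1}\leq C\ell^{2d-6d(k+2)}\leq\ell^{-3d(k+3)}$.
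\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_criterion}]
Let $m=\lfloor n^\beta\rfloor$ and $\eta=n^{-(d-2)/2}$. By \eqref{e_criterion} and
Lemma~\ref{l_tools}(ii),
\begin{equation}
\label{e_shifted}
 \IP[\Lambda_m\nconn{h+4\eta}\partial\Lambda_{2n}]\leq Cn^{-d-5/2}\leq n^{-d-2}.
\end{equation}
In particular, the assumption of Theorem~\ref{t_boost} holds at level $h+2\eta$.

Let $B$ be the event that at least one of the following happens:
\begin{itemize}
\item $\Lambda_m\nconn{h+3\eta}\partial\Lambda_{2n}$;
\item there are two $(h+3\eta)$-open paths in $\Lambda_n$ from $\Lambda_{m+1}$ to
$\partial\Lambda_n$ that lie in different $(h+\eta)$-clusters of $\Lambda_n$.
\end{itemize}
Then $B$ is supported on $\Lambda_{2n}$, and
\[
 B^\eta\subseteq\{\Lambda_m\nconn{h+4\eta}\partial\Lambda_{2n}\}\cup\cA_{h+2\eta}(m+1,n).
\]
So $\IP[B^\eta]\leq2n^{-4/3}$ by \eqref{e_shifted} and Theorem~\ref{t_boost}. Take for $\GG$ the
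plane, and let $L=2n$. A path realizing $\Cr(B^\eta,L)$ visits one of the $8L$ vertices of
$\GG\cap\partial\Lambda_L$. Therefore $\IP[\Cr(B^\eta,L)]\leq Cn^{-1/3}\leq L^{-1/4}$, and
Lemma~\ref{l_renorm} applies.

Call a vertex of $\GG$ \emph{good} if it is not $B$-bad. Suppose that all nearest-neighbor components
of good vertices are finite. Let $U$ be the union of $\GG\cap\Lambda_L$ and of the good components
that meet it or are adjacent to it. The exterior vertex boundary of $U$ in $\GG$ consists of bad
vertices and is $*$-connected~\cite{Timar}. It contains a point $re_1$ with $r>L$, and a point of the
opposite half-axis. If $L_k\leq r<L_{k+1}$, then the translate of $\Cr(B,L_k)$ by $jL_ke_1$ occurs for
$j=\lfloor r/L_k\rfloor+1\in\{2,\dots,\ell\}$. Our supposition thus has probability at most
$\sum_{k\geq0}\ell^{1-3d(k+2)}<1$. So with positive probability there is an infinite nearest-neighbor
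path of good vertices.

For each vertex $y$ of this path, choose an $(h+3\eta)$-open path from $\Lambda_m(y)$ to
$\partial\Lambda_{2n}(y)$. If $y,y'$ are consecutive, both chosen paths go from $\Lambda_{m+1}(y)$ to
$\partial\Lambda_n(y)$. Since $y$ is good, they belong to the same $(h+\eta)$-cluster. Hence all the
chosen paths lie in one infinite $(h+\eta)$-cluster, and $\theta(h+\eta)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_main}]
For $j\in\{1,3\}$ let $n_j=R^{400d^2j}$, so that $n_j^\beta=R^j$. We have
$h>h_*-n_j^{-(d-2)/2}$, so Theorem~\ref{t_criterion} gives
\begin{equation}
\label{e_contra}
 \IP[\Lambda_{R^j}\nconn{h}\partial\Lambda_{2n_j}]>n_j^{-2d-5}.
\end{equation}
The case $j=1$ implies \eqref{e_block}.

Let $F=\{\Lambda_R\conn{h}\partial\Lambda_{2R}\}$ and $\eta=R^{-(d-2)/2}$. We claim that
$\IP[F]>1/R$. Otherwise, by Lemma~\ref{l_tools}(ii), the same crossing at level $h-2\eta$ has
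probability at most $CR^{-1/2}\leq R^{-1/4}$. Lemma~\ref{l_renorm}, with $\GG=\Z^d$, $L=R$ and
$B=\{\phi_0\geq h-\eta\}$, then yields $\theta(h-\eta)=0$. This is impossible, because $h-\eta<h_*$.

The number of $R$-tiles $B_z$ contained in $\Lambda_{R^3}$ is between $cR^d$ and $CR^d$. Condition on
the field outside these tiles. The translates of $F$ by their centers $z$ become independent. By
Lemma~\ref{l_tools}(iii), each of them has conditional probability at least $cR^{-2}$, except on an
event of probability at most $CR^de^{-cR}$. As $d\geq3$, the probability that none of them occurs is
at most $e^{-cR}$.

Combining this with \eqref{e_contra} for $j=3$, we find that with probability at least
$\frac12n_3^{-2d-5}$ one of these translates occurs while $\Lambda_{R^3}$ is not connected to
$\partial\Lambda_{2n_3}$. On this event there is $x\in\Lambda_{R^3}$ whose $h$-cluster has radius
around $x$ between $R$ and $3n_3$. By translation invariance,
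\[
 \IP[R\leq\rad(\cC_h)\leq3n_3]\geq\frac{n_3^{-2d-5}}{2|\Lambda_{R^3}|}
 \geq n_3^{-2d-6}=R^{-\kappa},
\]
which proves \eqref{e_tail}.
\end{proof}

Let us stress that we do \emph{not} prove $\theta(h_*)=0$. That would follow if the right-hand side of
\eqref{e_block} could be replaced by a positive constant, and our method gives only a power of $R$.

For Bernoulli percolation, the absence of an infinite critical cluster was recently proved in all
dimensions, through the inequality conjectured by Kozma and Nitzan~\cite{KN,Leder}. Another proof is
given in~\cite{WY1}, and polynomial decay of the one-arm probability in~\cite{Feng}. These arguments
rest on finite-graph inequalities for independent edges. We do not know an analogue of those
inequalities for the GFF, and none is used here.

\section{Proofs of the two-arm results}
\label{s_proofs}

We first verify the auxiliary lemma.

\begin{proof}[Proof of Lemma~\ref{l_tools}]
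(i) Write $\phi=\widetilde\phi+H$, where $H_x=\IE[\phi_x\mid\phi_{K_1}]$ and $\widetilde\phi$ is
independent of $\phi_{K_1}$. Let $q(x,y)$ be the probability that simple random walk from $x$ enters
$K_1$ at $y$. Then $H_x=\sum_{y\in K_1}q(x,y)\phi_y$. By the strong Markov property, for $x\in K_2$,
\[
 \operatorname{Var}H_x=\sum_{y\in K_1}q(x,y)g(x,y)\leq Cs^{2-d}.
\]
So $G=\{\max_{K_2}|H|\leq\delta/2\}$ satisfies $\IP[G^c]\leq\varepsilon$. Let $H'$ be a copy of $H$
independent of $\phi$, and let $G'$ be the corresponding event. The field $\phi'=\widetilde\phi+H'$ is
a GFF, and $(\phi',H')$ is independent of $\phi_{K_1}$. On $G\cap G'$ we have $|\phi-\phi'|\leq\delta$
on $K_2$, so $\phi\in A$ implies $\phi'\in A^\delta$. The claim follows.

(ii) Let $e$ be the equilibrium measure of $\Lambda_{2n}$, whose total mass is
$\operatorname{cap}(\Lambda_{2n})\leq Cn^{d-2}$. The law of $\phi+t$ on $\Lambda_{2n}$ has density
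\[
 \exp\Big(t\sum_xe(x)\phi_x-\tfrac12t^2\operatorname{cap}(\Lambda_{2n})\Big)
\]
with respect to that of $\phi$. The second moment of this density is
$\exp(t^2\operatorname{cap}(\Lambda_{2n}))\leq C$. Now use the Cauchy--Schwarz inequality.

(iii) By the Markov property, it is enough to condition on the field on
$K_1=\partial\Lambda_{m^2+1}$. Apply (i) to $A=F^c$, with $K_2=\Lambda_{2m}$, $s=m^2/2$ and
$\delta=m^{-(d-2)/2}$. Then $\varepsilon\leq e^{-cm}$. Since $F$ is increasing,
$A^\delta\subseteq\{\phi-\delta\notin F\}$. So on $G$ the conditional probability of $F$ is at least
$\IP[\phi-\delta\in F]-\varepsilon$. Finally, $\IP[\phi-\delta\in F]\geq c\,\IP[F]^2$ by (ii).
\end{proof}

The level $h$ is fixed in the rest of this section, and we drop it from the notation.

\begin{proof}[Proof of Proposition~\ref{p_count}]
\emph{Step 1: a two-point bound.} We claim that
\begin{equation}
\label{e_twopoint}
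 \IP[x\leftrightarrow y\text{ in }\Lambda_{2m}]\geq cm^{-10d^2}
 \qquad\text{for all distinct }x,y\in\Lambda_m.
\end{equation}
Let $1\leq k\leq m$. By the assumption and a union bound, some $v\in\partial\Lambda_k$ is connected to
$0$ in $\Lambda_k$ with probability at least $cm^{-3d}$. By symmetry we may take $v_1=k$. Reflecting in
the hyperplane $\{x_1=k\}$ and using the FKG inequality, we get
\[
 \IP[0\leftrightarrow2ke_1\text{ in }\Lambda_k\cup\Lambda_k(2ke_1)]\geq cm^{-6d}.
\]
Also, two given neighbors are both open with probability at least
$\IP[\phi_0\geq h]^2\geq m^{-4d}$. One can go from $x$ to $y$ inside $\Lambda_m$ by changing the
coordinates one at a time, using for each coordinate at most one jump of even length $2k\leq2m$ and at
most one unit step. The FKG inequality now gives \eqref{e_twopoint}.

\emph{Step 2: a monotone combination.} Let $\mathcal Z$ be the set of centers of $m$-tiles that lie in
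$\Lambda_{n/2}$. Then $|\mathcal Z|\geq c(n/m^2)^d$, and $\overline B_z\subseteq\Lambda_{3n/4}$ for
$z\in\mathcal Z$. Fix distinct $x,y\in\Lambda_m$. For $z\in\mathcal Z$, define
\begin{align*}
 E_z&=\{z+x\text{ and }z+y\text{ belong to distinct boundary clusters of }\Lambda_n\},\\
 F_z&=\{z+x\leftrightarrow z+y\text{ in }\Lambda_{2m}(z)\},\\
 r_z&=\IP[F_z\mid\phi_w,\,w\notin B_z],\qquad \xi_z=r_z-\I{F_z}.
\end{align*}
By \eqref{e_twopoint} and Lemma~\ref{l_tools}(iii),
\begin{equation}
\label{e_rz}
 \IP[r_z<m^{-21d^2}]\leq e^{-cm}.
\end{equation}

Let $N_z$ be the number of boundary clusters that meet $\overline B_z$. Fix the field outside $B_z$.
Let $Y$ be the set of vertices of $\overline B_z\setminus B_z$ that are joined to $\partial\Lambda_n$ by
an open path in $\Lambda_n\setminus B_z$. The set $Y$ does not depend on the field in $B_z$, and $N_z$
is the number of clusters of $\Lambda_n$ that meet $Y$. Hence $N_z$ is decreasing in the field in $B_z$.

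If raising the field in $B_z$ destroys $E_z$, then two of these clusters have merged, and $N_z$ has
dropped by at least one. Therefore $N_z-\I{E_z}$ is decreasing as well. The variable $\xi_z$ is
decreasing in the field in $B_z$ and has conditional mean zero. By the conditional FKG inequality, and
since $E_z\cap F_z=\emptyset$,
\begin{equation}
\label{e_FKG}
 \IE[\xi_zN_z]\geq\IE[\xi_z\I{E_z}]=\IE[r_z\I{E_z}].
\end{equation}

\emph{Step 3: exploring the clusters.} For a boundary cluster $\cC$, let
\[
 Z(\cC)=\sum_{z\in\mathcal Z:\,\cC\cap\overline B_z\neq\emptyset}\xi_z,
\]
and let $k(\cC)$ be the number of terms in this sum. Then $\sum_z\xi_zN_z=\sum_\cC Z(\cC)$. Since the
closures are disjoint, $k(\cC)\leq|\cC\cap\Lambda_{3n/4}|$.

Reveal the field outside $\bigcup_{z\in\mathcal Z}B_z$, and fix $v\in\partial\Lambda_n$. Consider the
set of vertices joined to $v$ in $\Lambda_n$ by a path of revealed open vertices. As long as this set
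meets the closure of an unrevealed tile, reveal the first such tile in a fixed order. When the procedure
stops, the set is the cluster of $v$, and the revealed tiles are exactly those whose closure it meets.

By the conditional independence of the tiles, the successively revealed values of $\xi_z$ are martingale
differences, and they are bounded by $1$. Let $M_t$ be the sum of the first $t$ of them, kept constant
after the procedure stops. Azuma's inequality gives
\[
 \IP\big[|M_t|>\sqrt{8dt\log n}\,\big]\leq2n^{-4d}.
\]
Take a union bound over $v$ and over $t\leq|\Lambda_n|$. Outside an event of probability $Cn^{-2d}$,
every boundary cluster satisfies $|Z(\cC)|\leq\sqrt{8d\,k(\cC)\log n}$. On the exceptional event we use
$|\sum_z\xi_zN_z|\leq|\Lambda_n|$. This yields
\begin{equation}
\label{e_mart}
 \sum_{z\in\mathcal Z}\IE[\xi_zN_z]\leq C\sqrt{\log n}\,\big(1+\IE S(n)\big).
\end{equation}

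\emph{Step 4: conclusion.} By \eqref{e_rz}, \eqref{e_FKG} and \eqref{e_mart},
\[
 \frac1{|\mathcal Z|}\sum_{z\in\mathcal Z}\IP[E_z]
 \leq Cm^{21d^2+2d}n^{-d}\sqrt{\log n}\,\big(1+\IE S(n)\big)+e^{-cm}.
\]
For $z\in\mathcal Z$ we have $\Lambda_n\subseteq\Lambda_{2n}(z)$. So the translate of $\cA(m,2n)$ by $z$
implies $E_z$ for at least one of the at most $Cm^{2d}$ pairs $(x,y)$. Summing over the pairs, we obtain
\[
 \IP[\cA(m,2n)]\leq Cm^{21d^2+4d}n^{-d}\sqrt{\log n}\,\big(1+\IE S(n)\big)+Cm^{2d}e^{-cm}.
\]
Since $\log n\leq\sqrt m$ and $4d+\frac14<2d^2$, this implies \eqref{e_count} for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_uniform}]
We may assume that $n$ is large. Let $m=\lfloor n^\alpha\rfloor$. If
$\IP[0\leftrightarrow\partial\Lambda_m]<m^{-2d}$, a union bound over $\Lambda_m$ gives
$\IP[\cA(m,n)]\leq Cm^{-d}\leq Cn^{-\alpha}$.

Otherwise, apply Proposition~\ref{p_count} with $n/2$ in place of $n$. There are at most $Cn^{d-1}$
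boundary clusters, and they are disjoint, so $S(n/2)\leq Cn^{d-1/2}$ by the Cauchy--Schwarz inequality.
Thus
\[
 \IP[\cA(m,n)]\leq Cm^{23d^2}n^{-1/2}\leq Cn^{-1/25}\leq Cn^{-\alpha}.\qedhere
\]
\end{proof}

It remains to bound $S$ more carefully when arms are present everywhere. A cluster that does not fill most
of the box then comes close to other clusters along its whole surface, and for $d\geq3$ that surface is much
larger than the square root of its volume.

\begin{proof}[Proof of Theorem~\ref{t_boost}]
Put $a(r)=\IP[\cA(m+1,r)]$. Let $16^{-14}n\leq r\leq n/2$ and $Q=\Lambda_{7r/8}$. We bound $\IE S(r)$ in
terms of $a(r/8)$.

Let $\mathcal H$ be the event that $\Lambda_m(y)\leftrightarrow\partial\Lambda_n(y)$ for every $y\in Q$. By
assumption, $\IP[\mathcal H^c]\leq Cn^{-2}$. On $\mathcal H$, every box $\Lambda_m(y)$ with $y\in Q$ meets a
boundary cluster of $\Lambda_r$. For a boundary cluster $\cC$ of $\Lambda_r$ that meets $\Lambda_{3r/4}$, set
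\[
 W(\cC)=\{y\in Q:\Lambda_m(y)\cap\cC\neq\emptyset\}.
\]
This set contains $\cC\cap Q$, so
\begin{equation}
\label{e_W}
 |W(\cC)|\geq|\cC\cap\Lambda_{3r/4}|\qquad\text{and}\qquad|W(\cC)|\geq cr.
\end{equation}
Each $y\in Q$ belongs to $W(\cC)$ for at most $|\Lambda_m|$ clusters $\cC$. Consequently, at most
$2|\Lambda_m|$ clusters satisfy $|W(\cC)|>|Q|/2$. Their total contribution to $S(r)$ is at most
$Cm^dr^{d/2}$.

Now suppose that $\mathcal H$ occurs and $|W(\cC)|\leq|Q|/2$. By the isoperimetric inequality in a
cube~\cite{BL}, at least $c|W(\cC)|^{(d-1)/d}$ vertices $y\in W(\cC)$ have a neighbor
$y'\in Q\setminus W(\cC)$. For such $y$, the box $\Lambda_m(y')$ meets a boundary cluster other than $\cC$.
Hence $\Lambda_{m+1}(y)$ meets two distinct boundary clusters. As $\Lambda_{r/8}(y)\subseteq\Lambda_r$, the
translate of $\cA(m+1,r/8)$ by $y$ occurs.

Let $T$ be the number of $y\in Q$ for which this translate occurs, so that $\IE T=|Q|\,a(r/8)$. We have shown
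that, on $\mathcal H$,
\[
 \sum_{\cC:\,|W(\cC)|\leq|Q|/2}|W(\cC)|^{(d-1)/d}\leq Cm^dT.
\]
Since $\frac{d-1}d-\frac12\geq\frac16$, it follows from \eqref{e_W} that these clusters contribute at most
$Cm^dr^{-1/6}T$ to $S(r)$. On $\mathcal H^c$ we use $S(r)\leq|\Lambda_r|$. Altogether,
\begin{equation}
\label{e_S}
 \IE S(r)\leq Cm^d\big(r^{d/2}+r^{d-1/6}a(r/8)\big)+Cr^dn^{-2}.
\end{equation}

The assumption of the theorem implies
\[
 \IP[0\leftrightarrow\partial\Lambda_{m+1}]\geq\frac1{2|\Lambda_m|}\geq(m+1)^{-2d}.
\]
So Proposition~\ref{p_count} applies with $m+1$ and $r$ in place of $m$ and $n$. Insert \eqref{e_S} into
\eqref{e_count}, and note that $m^{24d^2}\leq n^{0.06}$. For large $n$ we obtain
\[
 a(2r)\leq Cn^{0.06}\big(n^{-1/6}a(r/8)+n^{-3/2}\big)\leq n^{-1/10}a(r/8)+n^{-7/5}.
\]
Use this inequality successively for $2r=16^{-j}n$, $j=0,\dots,13$, and bound $a(16^{-14}n)$ by $1$. The
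result is $a(n)\leq3n^{-7/5}\leq n^{-4/3}$, as required.
\end{proof}

\end{document}
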